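\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{An $h$-principle for weak solutions of the Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $h$-principle for weak solutions of the Einstein equations, defined through Naber's gradient estimate on path space. On a closed manifold of dimension $n\geq 3$, every metric with $0<\Ric-\lambda g<\frac12(R-n\lambda)g$ is a noncollapsed limit of weak solutions of $\Ric=\lambda g$. These solutions are themselves noncollapsed Ricci limit spaces, all their tangent cones are Euclidean, and they are nowhere smooth. It follows that: (1) weak solutions have no $\eps$-regularity and no partial regularity, (2) every closed manifold of dimension at least three carries a weak solution with any given negative Einstein constant, (3) every metric of positive sectional curvature on such a manifold is a limit of weakly Ricci-flat spaces.
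\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Naber \cite{Naber}, a Riemannian manifold is Ricci-flat exactly when the estimate
\begin{equation}\label{eq-naber}
|\nabla_x\mathbb E_x[F]|\leq \mathbb E_x[|\nabla^\parallel F|]
\end{equation}
holds for all test functions $F$ on path space. He proposed to use this as the definition of a weak solution of the Einstein equations. Choi-Haslhofer \cite{CH} proved that noncollapsed limits of Ricci-flat manifolds are weak solutions, by showing that Brownian motion misses their singular set, and they later did the same for the Ricci flow \cite{CH2}.

Such limit spaces are very regular. They are smooth near every point with a Euclidean tangent cone \cite{Anderson,CC}, and their singular set has codimension four \cite{CN,JN}. The basic question about the weak formulation is how much of this follows from \eqref{eq-naber} alone. We show that not even smoothness at a single point follows, and that weak solutions exist in great abundance.

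Throughout, $M$ is a closed connected manifold of dimension $n\geq 3$. We consider metrics $d$ on $M$ such that $(M,d,m)$, with $m=\mathcal H^n$, is a noncollapsed limit of manifolds with Ricci curvature bounded below. Such a space has a Brownian motion $X_t$ generated by $\Delta$. It also has tangent spaces almost everywhere, a Hessian, a connection Laplacian and a measure-valued Ricci tensor, see Gigli \cite{Gigli}. A \emph{stochastic parallel transport} is a family of linear isometries $P_t:T_{X_t}M\to T_{X_0}M$, adapted to the Brownian path and with $P_0=\mathrm{id}$, such that every eigenfunction $\varphi$ of $\Delta$ satisfies the It\^o formula
\begin{equation}\label{eq-ito}
d\big(P_t\nabla\varphi(X_t)\big)=P_t\nabla^2\varphi(dX_t)+P_t(\Delta\nabla\varphi)(X_t)\,dt.
\end{equation}
Here $\Delta\nabla\varphi$ is the connection Laplacian of $\nabla\varphi$. On a smooth manifold this is the usual notion. Test functions are the functions $F=f(X_{t_1},\ldots,X_{t_k})$, where $f$ is a finite sum of products of Lipschitz functions of the individual variables.

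\begin{definition}[cf. \cite{Naber,CH}]\label{def-weak}
We call $(M,d)$ a \emph{weak solution} of $\Ric=\lambda g$ if it has a stochastic parallel transport and
\begin{equation}\label{eq-weak}
|\nabla_x\mathbb E_x[F]|\leq \mathbb E_x\Big[\Big|\sum_{i=1}^k e^{-\lambda t_i}P_{t_i}\nabla^{(i)}f(X_{t_1},\ldots,X_{t_k})\Big|\Big]
\end{equation}
for all test functions $F$ and almost every $x$.
\end{definition}

For $\lambda=0$ this is \eqref{eq-naber}. For $\lambda\neq0$ it implies the gradient estimate defining the two-sided bound $\mathrm{BR}(|\lambda|,\infty)$, see Section \ref{sec-app}.

For a smooth metric $g$ we write $h(g)=\Ric_g-\lambda g$. We call $g$ a \emph{strict subsolution} if
\begin{equation}\label{eq-sub}
0<h(g)<\tfrac12\big(\tr h(g)\big)\,g .
\end{equation}
Let $\cS_\lambda$ be the set of strict subsolutions on $M$. Let $\cX_\lambda$ be the set of metrics $d$ on $M$ that are uniform limits of distance functions $d_{g_i}$ with $g_i\in\cS_\lambda$. With the topology of uniform convergence, $\cX_\lambda$ is a Baire space, and its elements are noncollapsed Ricci limit spaces homeomorphic to $M$. Our main result is the following:

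\begin{theorem}\label{thm-main}
For every $\lambda\in\mathbb R$, all $d$ in a dense $G_\delta$ subset of $\cX_\lambda$ have the following properties:
\begin{enumerate}[(i)]
\item $(M,d)$ has a unique stochastic parallel transport and is a weak solution of $\Ric=\lambda g$.
\item The measure-valued Ricci tensor of $(M,d)$ equals $\lambda\langle\cdot,\cdot\rangle\,m$.
\item Every tangent cone at every point is $\mathbb R^n$.
\item No nonempty open subset is locally isometric to a smooth Riemannian manifold.
\end{enumerate}
In particular, for every strict subsolution $g$ the distance $d_g$ is a uniform limit of metrics with these properties.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item The condition $h(g)\geq0$ is necessary for $g$ to be a limit of spaces with $\Ric\geq\lambda$. Condition \eqref{eq-sub} describes the interior of the convex cone spanned by the orthogonal projections of rank two. These projections are the Ricci tensors concentrated on cone singularities of codimension two. We do not prove that the upper inequality is necessary.
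\item We define the parallel gradient through stochastic parallel transport, which is the formula used for smooth manifolds in \cite{Naber,CH}. Naber also gives a purely metric construction of $|\nabla^\parallel F|$ in \cite[Section 14]{Naber}. We do not compare the two constructions on our spaces. Property (ii) is independent of either.
\end{enumerate}
\end{remark}

The proof rests on a statement about smooth metrics. Set
\begin{equation}\label{eq-m}
\mathfrak e(g):=\inf_\psi\int_M\Big(|\nabla\psi|^2+\psi^2+(1-\psi)^2\tr h(g)\Big)\,dV_g,
\end{equation}
where $\psi:M\to[0,1]$ is Lipschitz. This number is small if almost all of $h(g)$ sits on a set of small capacity, that is, on a set which Brownian motion is unlikely to hit.

\begin{theorem}\label{thm-conc}
For every $g\in\cS_\lambda$ and $\delta>0$ there is a $g'\in\cS_\lambda$ with $\sup|d_{g'}-d_g|<\delta$ and $\mathfrak e(g')<\delta$.
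\end{theorem}

We now turn to three applications. The first concerns regularity. Properties (iii) and (iv) rule out any $\eps$-regularity or partial regularity theorem for weak solutions, even for topological manifolds that are noncollapsed Ricci limits. In particular, the weak solutions of Theorem \ref{thm-main} are not noncollapsed limits of Einstein manifolds. For comparison, Antonelli-Sz\'ekelyhidi \cite{AS} prove regularity for noncollapsed RCD spaces that are assumed to be Riemannian manifolds with bounded Ricci curvature outside a set of codimension greater than two. Theorem \ref{thm-main} shows that such a hypothesis cannot be replaced by the weak equation.

The second application concerns existence. Many closed manifolds, such as $S^1\times S^2$ and $T^4\#T^4$, carry no smooth Einstein metric \cite{Besse}. For weak solutions there is no obstruction:

\begin{theorem}\label{thm-exist}
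For every $\lambda<0$, every closed manifold of dimension $n\geq3$ carries a weak solution of $\Ric=\lambda g$. Moreover, for every Riemannian metric $g$ on $M$ and all sufficiently negative $\lambda$, the distance $d_g$ is a uniform limit of weak solutions with Einstein constant $\lambda$.
\end{theorem}

The third application concerns the Ricci-flat case:

\begin{theorem}\label{thm-flat}
If $(M,g)$ has positive sectional curvature, or is Einstein with positive Einstein constant, then $d_g$ is a uniform limit of weak solutions of $\Ric=0$.
\end{theorem}

The closest earlier results concern polyhedra. The boundary of a convex polytope is flat outside a closed set of capacity zero, so the argument of \cite{CH} applies to it. Petrunin \cite{Petrunin} approximated Riemannian manifolds by polyhedra with a lower curvature bound, under a positivity condition on the full curvature tensor and a topological assumption. These spaces are smooth on an open dense set, and their singularities are visible in the tangent cones. Li-Naber \cite{LN} constructed limit spaces whose singular strata are Cantor sets.

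Theorem \ref{thm-main} is in the spirit of Rivi\`ere's everywhere discontinuous harmonic maps \cite{Riviere}. We take the use of subsolutions and Baire category from the work of De Lellis-Sz\'ekelyhidi on the Euler equations \cite{DLS}, see also Zamfirescu \cite{Zam} for generic convex surfaces. The role of the logarithmic capacity of thin holes is familiar from Cioranescu-Murat \cite{CM}, and gaining Ricci curvature by a local conformal change goes back to Ehrlich \cite{Ehrlich}. For other work on parallel transport on singular spaces see \cite{CGP,Misumi}.

\bigskip

The paper is organized as follows. In Section \ref{sec-conc}, we prove Theorem \ref{thm-conc}. The main step moves a definite fraction of the curvature in a small box into a smoothed cone singularity along a minimal disc, while preserving \eqref{eq-sub}. In Section \ref{sec-main}, we prove Theorem \ref{thm-main}. We show that generic limits satisfy the Bochner identity and that Brownian motion avoids the set where their gradients degenerate, and we then construct parallel transport. In Section \ref{sec-app}, we derive the applications.

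\section{Proof of the concentration theorem}\label{sec-conc}

Let $\cC$ be the open convex cone of symmetric $n\times n$ matrices $h$ with $0<h<\frac12(\tr h)I$. It contains $I$, since $n\geq3$, and its closure contains all orthogonal projections of rank two. For $h\in\overline\cC$, let $\dep(h)$ be the distance from $h$ to the complement of $\cC$. This function is superadditive on $\overline\cC$.

\begin{lemma}\label{lem-alg}
\begin{enumerate}[(a)]
\item For every $h\in\cC$ there is an orthogonal projection $\Pi$ of rank two with $h-n^{-2}(\tr h)\Pi\in\cC$.
\item Let $\Pi$ be the orthogonal projection onto a plane $V$, let $a>0$, and let $B$ be symmetric with vanishing $V\times V$ and $V^\perp\times V^\perp$ blocks. Then $\mathrm{dist}(a\Pi+B,\overline\cC)\leq C(n)|B|^2/a$.
\item If $S\geq0$ has rank two and its nonzero eigenvalues are at least $s$, then $N=(n-2)S+(\tr S)I$ lies in $\cC$ and has depth at least $s/n$.
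\end{enumerate}
\end{lemma}

\begin{proof}
(a) Diagonalize $h$, and take $t>0$ small, so that $h-tI\in\cC$. The vertices of the polytope $\{0\leq x_i\leq1,\ \sum x_i=2\}$ have two entries equal to one and all others zero. Hence $h-tI=\sum_{i<j}s_{ij}\Pi_{ij}$, where $s_{ij}\geq0$ and the $\Pi_{ij}$ are coordinate projections. The largest coefficient is at least $\tr(h-tI)/(n(n-1))$, which exceeds $n^{-2}\tr h$ for small $t$.

(b) The projection onto the graph of $L:V\to V^\perp$ is $\Pi+L+L^T+O(|L|^2)$, uniformly in $L$. Choose $L$ with $L+L^T=B/a$.

(c) Both $N$ and $\frac12(\tr N)I-N=(n-2)((\tr S)I-S)$ are at least $sI$.
\end{proof}

The heart of the paper is the following local construction.

\begin{proposition}\label{prop-local}
There is a constant $c=c(n)\in(0,1)$ with the following property. Let $g\in\cS_\lambda$ and $x\in M$. For all small $\eps>0$ there is a closed set $Q_\eps$ with $B(x,\eps/C)\subseteq Q_\eps\subseteq B(x,C\eps)$, where $C$ is independent of $\eps$. For all $\eta\in(0,\frac1{10})$ there are a metric $g'=g'_{\eps,\eta}\in\cS_\lambda$ and a Lipschitz function $\psi=\psi_{\eps,\eta}:M\to[0,1]$, with $g'-g$ and $\psi$ supported in $Q_\eps$, such that:
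\begin{enumerate}[(i)]
\item As $\eps\to0$, uniformly in $\eta$, we have $g'\geq(1-o(1))g$ and
\[
\int_{Q_\eps}|g'-g|_g^n\,dV_g=o(1)\,\mathrm{Vol}_g(Q_\eps).
\]
\item $\int_{Q_\eps}(1-\psi)^2\tr h(g')\,dV_{g'}\leq(1-c)\int_{Q_\eps}\tr h(g)\,dV_g$.
\item For fixed $\eps$, we have $\|\psi\|_{W^{1,2}(g')}\to0$ as $\eta\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h_0=h(g)(x)$ and $\sigma=n^{-2}\tr h_0$. Let $\Pi$ be given by Lemma \ref{lem-alg}(a), and put $d_0=\dep(h_0-\sigma\Pi)>0$.

\medskip

\emph{Step 1: An adapted frame.}
There is a smooth minimal submanifold $\Sigma$ of dimension $n-2$ through $x$ with $T_x\Sigma=\ker\Pi$. Indeed, after rescaling the metric is almost Euclidean. The implicit function theorem then solves the Dirichlet problem with small affine boundary data, and these data can be adjusted to obtain the prescribed $1$-jet.

Take Fermi coordinates $(Y,Z)\in\mathbb R^{n-2}\times\mathbb R^2$ about $\Sigma$, centered and orthonormal at $x$. Let $V$ be the integrable distribution spanned by $\partial_{Z^1},\partial_{Z^2}$, and let $H=V^\perp$. We use indices $a,b,c$ for $V$ and $i,j,k$ for $H$. The Gram-Schmidt process gives smooth orthonormal frames of $V$ and $H$ of the form
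\begin{equation}\label{eq-frame}
\begin{aligned}
e_a&=\partial_{Z^a}+\sum_b O(|Z|^2)\,\partial_{Z^b},\\
e_i&=\partial_{Y^i}+\sum_jO(|Y|+|Z|)\,\partial_{Y^j}+\sum_bO(|Z|)\,\partial_{Z^b}.
\end{aligned}
\end{equation}
Write $[e_\alpha,e_\beta]=\sum c_{\alpha\beta}^\gamma e_\gamma$. Then $c_{ab}^i=0$, and
\begin{equation}\label{eq-special}
c_{ab}^c=O(|Z|),\qquad c_{ij}^a=O(|Z|),\qquad \sum_i c_{ia}^i=O(|Z|).
\end{equation}
The first bound follows from \eqref{eq-frame}. The second holds because the $e_i$ are tangent to $\Sigma$, and the third because $\Sigma$ is minimal.

For a large number $A\geq1$, set
\[
y=\frac{Y}{A\eps},\qquad z=\frac Z\eps,\qquad \rho=|z|,\qquad r=(\rho^2+\eta^2)^{1/2},\qquad \ell=\log\frac2r,
\]
and let $Q_\eps=\{|y|\leq1,\ |z|\leq1\}$.

\medskip

\emph{Step 2: Definition of the metric.}
Fix smooth cutoff functions $\chi(y),\chi_1(y),\xi(z)$ with values in $[0,1]$, depending only on $n$, as follows. The function $\chi\not\equiv0$ is supported in $\{|y|<\frac12\}$. The function $\chi_1$ equals one on $\{|y|\leq\frac12\}$ and is supported in $\{|y|<1\}$. The function $\xi$ is radial, equals one on $\{\rho\leq\frac12\}$, and is supported in $\{\rho<\frac34\}$.

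Fix also smooth radial probability densities $k$ and $b_0$ on $\mathbb R^2$, supported in $\{\rho<1\}$ and $\{\frac34<\rho<1\}$ respectively. Put
\[
k_\eta(z)=\eta^{-2}k(z/\eta),\qquad \zeta=\frac{\xi\,r^{-3/2}}{4\pi},\qquad b=\Big(1+\int\zeta\Big)b_0 .
\]
Since $\int\zeta\leq1$, we have $b\leq b_*:=2\max b_0$. Let $\phi$ be the radial, compactly supported solution of
\[
-\Delta\phi=k_\eta+\zeta-b .
\]
The integral of the right hand side over any disc centered at the origin is nonnegative, and it is at most $C\rho^2/r^2$ for the disc of radius $\rho$. Hence $\phi$ is supported in $\{\rho<1\}$, and
\[
0\leq\phi\leq C\ell,\qquad|\nabla\phi|\leq C/r,\qquad|\nabla^2\phi|\leq C/r^2 .
\]
For a small number $\tau\in(0,1)$ we define
\begin{equation}\label{eq-metric}
\begin{gathered}
v=\eps^2\frac{\sigma}{b_*}\chi(y)^2\phi(z),\qquad w=-\eps^2\tau\chi_1(y)\,\xi(z)\,r^{5/4},\\
g'=e^{2w}\big(g|_H+e^{2v}g|_V\big).
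\end{gathered}
\end{equation}
The function $v$ creates a smoothed cone singularity along $\Sigma$. The function $w$ creates curvature that is deep inside $\cC$ near $\Sigma$, and this will absorb the errors.

We choose $\tau$ first, then $A$, and then $\eps$. Below, $C$ denotes constants independent of $\tau,A,\eps,\eta$. The letter $\kappa$ denotes any quantity of the form $C/A+o(1)$, where $o(1)\to0$ as $\eps\to0$ for fixed $A$, uniformly in $\eta$. Since $0\leq v\leq C\eps^2\ell$, for small $\eps$ we have
\begin{equation}\label{eq-slack}
\ell^2e^{4v}\leq Cr^{-1/16}.
\end{equation}
Assertion (i) follows from $|w|\leq C\eps^2$ and $1\leq e^{2v}\leq(2/\rho)^{C\eps^2}$.

\medskip

\emph{Step 3: The Ricci tensor.}
Let $S$ be the Hessian of $\xi r^{5/4}$ in $z$, extended by zero to an $n\times n$ matrix. Set
\[
N=(n-2)S+(\tr S)I,\qquad a=e^{-2v}\frac{\sigma}{b_*}\chi^2(k_\eta+\zeta-b),\qquad \omega=e^{-2v}r^{-3/4}.
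\]

\begin{claim}\label{claim-ricci}
In the $g'$-orthonormal frame $(e^{-w}e_i,e^{-w-v}e_a)$ we have
\begin{equation}\label{eq-ricci}
e^{2w}h(g')=h_0+a\Pi+\tau\chi_1e^{-2v}N+B+E,
\end{equation}
where the symmetric matrix $B$ has only mixed entries, and
\begin{equation}\label{eq-errors}
|B|\leq\kappa\chi\, r^{-17/16},\qquad |E|\leq\kappa\big(1+1_{\{\chi>0\}}\,\omega\big).
\end{equation}
\end{claim}

\begin{proof}[Proof of the claim]
Write $p_a=e_av$ and $q_i=e_iv$. Using \eqref{eq-frame}, $|Z|\leq\eps r$ and $|\nabla(\chi^2)|\leq C\chi$, we obtain
\begin{equation}\label{eq-deriv}
\begin{gathered}
|p|\leq C\eps\chi^2/r,\qquad|q|\leq C\eps\ell,\qquad|e_ie_jv|\leq\kappa\ell,\\
|e_ie_av|+|e_ae_iv|\leq\kappa\chi/r,\qquad\sum_ae_ae_av=\frac{\sigma}{b_*}\chi^2\Delta\phi+O(\eps^2).
\end{gathered}
\end{equation}

We first consider $\tilde g=g|_H+e^{2v}g|_V$. Its orthonormal frame $\tilde e_i=e_i$, $\tilde e_a=e^{-v}e_a$ satisfies, with summation over repeated indices,
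\begin{equation}\label{eq-brackets}
\begin{aligned}
[\tilde e_a,\tilde e_b]&=e^{-v}\big(c_{ab}^c\tilde e_c-p_a\tilde e_b+p_b\tilde e_a\big),\\
[\tilde e_i,\tilde e_a]&=e^{-v}c_{ia}^j\tilde e_j+c_{ia}^b\tilde e_b-q_i\tilde e_a,\\
[\tilde e_i,\tilde e_j]&=c_{ij}^k\tilde e_k+e^{v}c_{ij}^a\tilde e_a .
\end{aligned}
\end{equation}
By the Koszul formula, the components of the Ricci tensor are universal linear combinations of first derivatives and pairwise products of the structure functions. So each component of $\Ric_{\tilde g}$ is a sum of monomials of the types
\[
e(c),\quad cc,\quad cq,\quad qq,\quad cp,\quad qp,\quad pp,\quad e_\alpha e_\beta v,
\]
each multiplied by some $e^{sv}$ with $|s|\leq2$. Summed indices occur in pairs. Hence a monomial has an even number of $V$-indices in the two diagonal blocks, and an odd number in the mixed block.

The terms $e(c)$ and $cc$ add up to $\Ric_g+O(ve^{2v})$. By \eqref{eq-slack} and \eqref{eq-deriv}, this error and the terms $cq$, $qq$, $e_ie_jv$ are at most $\kappa r^{-1/16}$. The remaining terms in the mixed block are of the types $cp$, $qp$, $e_ie_av$ and $e_ae_iv$. They form $B$, and satisfy the bound in \eqref{eq-errors}.

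The remaining terms in the diagonal blocks are of the types
\[
e_ae_bv,\qquad pp,\qquad p\,c_{ia}^j,\qquad p\,c_{ab}^c,\qquad p\,c_{ij}^a .
\]
By \eqref{eq-special}, the last two types and the antisymmetric part of $e_ae_bv$ are $O(\eps^2)$. The coefficients of the first three types are universal, so we can read them off from the metrics
\[
\gamma_{ij}(Z)\,dY^idY^j+e^{2v(Z)}|dZ|^2 .
\]
In these models, the $2$-jet of $v$ and the $c_{ia}^j$ take arbitrary values at a point. Put $f=\log\sqrt{\det\gamma}$, so that $\partial_af=\sum_ic_{ia}^i$, and let $\Ric^0$ be the Ricci tensor for $v=0$. The standard formulas for such metrics give, in the orthonormal frames,
\begin{align*}
\Ric_{ij}&=e^{-2v}\Ric^0_{ij},\\
\Ric_{ab}&=e^{-2v}\Big(\Ric^0_{ab}-(\Delta v)\delta_{ab}+p_a\partial_bf+p_b\partial_af-\langle p,\partial f\rangle\delta_{ab}\Big).
\end{align*}
Thus the terms $pp$ cancel, and $c_{ia}^j$ is multiplied by $p$ only through its trace. By \eqref{eq-special}, that product is $O(\eps^2)$. We conclude that
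\[
\Ric_{\tilde g}=\Ric_g+a\Pi+B+O(\kappa r^{-1/16}).
\]
At a point where $\chi=0$, the $2$-jet of $v$ vanishes, so there is no error there. Note also that $r^{-1/16}\leq C\omega$ by \eqref{eq-slack}.

Next, we have the conformal change formula
\[
\Ric_{g'}=\Ric_{\tilde g}-(n-2)(\tilde\nabla^2w-dw\otimes dw)-\big(\tilde\Delta w+(n-2)|dw|^2_{\tilde g}\big)\tilde g .
\]
By \eqref{eq-frame} we have $|e_aw|\leq C\eps r^{1/4}$, $|e_iw|\leq C\eps$ and $e_ae_bw=-\tau\chi_1S_{ab}+O(\eps^2)$. The other second derivatives of $w$ in the frame are at most $\kappa$. By \eqref{eq-brackets}, the function $p$ enters $\tilde\nabla^2w$ only through terms $e^{-2v}p_a\,e_bw=O(\eps^2\chi^2\omega)$. All other first order terms are $O(\eps(e^v+|q|))$. Hence
\[
\tilde\nabla^2w=-\tau\chi_1e^{-2v}S+O\big(\kappa(1+1_{\{\chi>0\}}\omega)\big).
\]
Since $h(g)=h_0+o(1)$ on $Q_\eps$ and $\lambda(e^{2w}-1)=O(\eps^2)$, the claim follows.
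\end{proof}

\emph{Step 4: The new metric is a strict subsolution.}
Choose $\tau$ so small that $\tau|N|\leq d_0/2$ on $\{\rho\geq\frac12\}$. We have $a\geq-\sigma$ everywhere, so $\dep(h_0+a\Pi)\geq d_0$. On $\{\rho\geq\frac12\}$ we have $|B|+|E|\leq\kappa$. So there the right hand side of \eqref{eq-ricci} lies in $\cC$ once $\kappa$ is small.

On $\{\rho<\frac12\}$, the two nonzero eigenvalues of $S$ are at least $\frac5{16}r^{-3/4}$. Lemma \ref{lem-alg}(c) gives
\[
\dep(e^{-2v}N)\geq\frac{\omega}{4n}.
\]
At points with $\chi=0$ we have $a=0$, $B=0$ and $|E|\leq\kappa$, and $h_0$ absorbs the error. At points with $\chi>0$ we have $\chi_1=1$ and $a\geq C^{-1}\chi^2e^{-2v}r^{-3/2}$. By Lemma \ref{lem-alg}(b) and \eqref{eq-slack},
\[
\mathrm{dist}(a\Pi+B,\overline\cC)\leq\kappa\, e^{2v}r^{-5/8}=\kappa\,\omega\, e^{4v}r^{1/8}\leq\kappa\,\omega .
\]
Thus the right hand side of \eqref{eq-ricci} is within distance $\kappa(1+\omega)$ of a matrix of depth at least $d_0+\tau\omega/(4n)$. Taking $A$ large and then $\eps$ small, we obtain $g'\in\cS_\lambda$ for all $\eta$.

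\medskip

\emph{Step 5: Mass and capacity.}
Let
\[
\psi=\chi_1(y)\,\min\Big\{1,\Big(\frac{2\log\rho}{\log\eta}-1\Big)_+\Big\}.
\]
Then $\psi=1$ on the support of $\chi^2k_\eta$, and $\psi=0$ for $\rho\geq\sqrt\eta$. We have $dV_{g'}=e^{nw+2v}dV_g$ and $\tr B=0$. So \eqref{eq-ricci} bounds the density of $(1-\psi)^2\tr h(g')\,dV_{g'}$ with respect to $dV_g$ by $1+o(1)$ times
\[
e^{2v}\tr h_0+\frac{2\sigma}{b_*}\chi^2(\zeta-b)+C\tau r^{-3/4}+\kappa\big(e^{2v}+r^{-3/4}\big).
\]
This also holds on the support of $\chi^2k_\eta$, where $b=0$. Since $\int(\zeta-b)=-1$, the $dy\,dz$-average of this expression over $Q_\eps$ is at most
\[
(1-4c)\tr h_0+C\tau+\kappa,
\]
where $4c$ is the average of $2\chi^2/(\pi b_*n^2)$ over the unit ball. We require in addition that $C\tau\leq c\tr h_0$. Then (ii) follows for $\kappa$ small.

Finally, fix $\eps$. Up to a bounded factor, $\|\psi\|^2_{W^{1,2}(g')}$ equals
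\[
\int\sum_a(e_a\psi)^2\,dV_g+\int e^{2v}\Big(\sum_i(e_i\psi)^2+\psi^2\Big)\,dV_g .
\]
The first integral is $O(1/|\log\eta|)$. By \eqref{eq-frame}, the functions $e_i\psi$ are bounded independently of $\eta$. So the second integrand is $O(\rho^{-1/16})$, and it is supported in $\{\rho\leq\sqrt\eta\}$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conc}]
For $g\in\cS_\lambda$ and Lipschitz $\psi:M\to[0,1]$, put
\[
J(g,\psi)=\int(1-\psi)^2\tr h(g)\,dV_g .
\]
We show that for every $\delta'>0$ there is another such pair $(g',\psi')$ with
\begin{equation}\label{eq-step}
\begin{gathered}
\sup|d_{g'}-d_g|\leq\delta',\qquad\|\psi'\|_{W^{1,2}(g')}\leq\|\psi\|_{W^{1,2}(g)}+\delta',\\
J(g',\psi')\leq\big(1-\tfrac c2\big)J(g,\psi)+\delta'.
\end{gathered}
\end{equation}
Starting from $\psi=0$ and iterating \eqref{eq-step} finitely often, with errors whose sum is small, then gives the theorem.

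Let $t>0$. Consider all sets $Q_\eps$ from Proposition \ref{prop-local}, for all centers $x$, for which the errors $o(1)$ in (i) and the oscillation of $(1-\psi)^2$ are at most $t$. At each point these sets shrink with bounded eccentricity. By the Vitali covering theorem, finitely many disjoint ones $Q^1,\ldots,Q^K$ carry at least half of the integral $J(g,\psi)$. Modify $g$ in all of them, with a common parameter $\eta$, and call the result $g'$. Let $\psi^1,\ldots,\psi^K$ be the corresponding functions, and define
\[
1-\psi'=(1-\psi)\Big(1-\sum_j\psi^j\Big).
\]
By (ii),
\[
J(g',\psi')\leq\big(1-\tfrac c2\big)J(g,\psi)+t\int\tr h(g)\,dV_g .
\]

By (i), we have $g'\geq(1-t)g$, and $g'\to g$ in $L^n$ as $t\to0$, uniformly in $\eta$. Hence $\|\psi\|_{W^{1,2}(g')}\to\|\psi\|_{W^{1,2}(g)}$, and $d_{g'}\geq(1-t)d_g$. The $g$-gradient of $d_{g'}(x,\cdot)$ is bounded by the square root of the largest eigenvalue of $g'$, and this bound tends to $1$ in $L^{2n}$. By Morrey's inequality the functions $d_{g'}$ are equicontinuous, and every limit is $1$-Lipschitz in each variable. Hence $d_{g'}\to d_g$ uniformly.

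We fix $t$ small. By (iii), $\|\psi'-\psi\|_{W^{1,2}(g')}\to0$ as $\eta\to0$. This proves \eqref{eq-step}.
\end{proof}

\section{Proof of the $h$-principle}\label{sec-main}

The set $\cX_\lambda$ is a $G_\delta$ subset of a closed subset of $C(M\times M)$, so it is a Baire space. For $d\in\cX_\lambda$, the space $(M,d)$ is homeomorphic to $M$, so its Hausdorff dimension is at least $n$. It is therefore a noncollapsed Ricci limit \cite{CC}, and $(M,d,m)$ is an $\mathrm{RCD}(\lambda,n)$ space.

Let $H_t=e^{t\Delta}$, and let $\varphi_k$ be an orthonormal eigenbasis with $\Delta\varphi_k=-\mu_k\varphi_k$. The $\varphi_k$ are Lipschitz. At almost every point, their gradients span the $n$-dimensional tangent space. We use the following known facts.

\smallskip

(F1) \emph{Calculus} \cite[Chapter 3]{Gigli}. Let $u,u'$ be Lipschitz functions with Laplacian in $W^{1,2}$. Their Hessians are in $L^2$. The function $\langle\nabla u,\nabla u'\rangle$ lies in $W^{1,2}$, with gradient $\nabla^2u(\nabla u')+\nabla^2u'(\nabla u)$. Moreover,
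\begin{equation}\label{eq-bochner}
\tfrac12\Delta|\nabla u|^2-\big(\langle\nabla u,\nabla\Delta u\rangle+|\nabla^2u|^2+\lambda|\nabla u|^2\big)m
\end{equation}
is a nonnegative measure. By definition it equals $\mathbf{Ric}(\nabla u,\nabla u)-\lambda|\nabla u|^2m$, where $\mathbf{Ric}$ is the measure-valued Ricci tensor. Its total mass is
\[
\mathcal R(u)=\int\big((\Delta u)^2-\lambda|\nabla u|^2-|\nabla^2u|^2\big)\,dm .
\]

(F2) \emph{Convergence} \cite{CC,DG,AH}. If $d_j\to d$ in $\cX_\lambda$, then the measures and the spectra converge. Along a subsequence, the eigenfunctions converge to an eigenbasis, uniformly and strongly in $W^{1,2}$, with uniform Lipschitz bounds. The inner products of their gradients converge strongly in $L^p$ for $p<\infty$. If $u_j\to u$ strongly in $W^{1,2}$ with $\|\Delta u_j\|_{L^2}$ bounded, then $\int|\nabla^2u|^2\leq\liminf\int|\nabla^2u_j|^2$.

\subsection{Generic limit spaces}

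We measure the failure of the Einstein equations by
\[
D(d)=\sup\big\{\mathcal R(H_1f):\|f\|_{L^2}\leq1\big\}.
\]
Let $G_{kl}$ be the quasi-continuous representative of $\langle\nabla\varphi_k,\nabla\varphi_l\rangle$. Let $\cZ(d)$ be the set where all the matrices $(G_{kl})_{k,l\leq L}$ have rank less than $n$. Up to a set of zero capacity, it is independent of the eigenbasis. Here $\Cp$ denotes the $W^{1,2}$-capacity.

\begin{proposition}\label{prop-generic}
The metrics $d\in\cX_\lambda$ with $D(d)=0$ and $\Cp(\cZ(d))=0$ contain a dense $G_\delta$ set.
\end{proposition}

\begin{proof}
The main point is the following claim.

\begin{claim}\label{claim-usc}
If $g\in\cS_\lambda$ and $d_j\to d_g$ in $\cX_\lambda$, then
\[
\limsup_{j\to\infty}\big(D(d_j)+\Cp(\cZ(d_j))\big)\leq C\,\mathfrak e(g),
\]
where $C$ depends only on $n$, $\lambda$, an upper diameter bound and a lower volume bound for $g$.
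\end{claim}

\begin{proof}[Proof of the claim]
We may pass to subsequences. Fix a smooth function $\psi:M\to[0,1]$, and write $\mathfrak e(g,\psi)$ for the integral in \eqref{eq-m}. The infimum over smooth $\psi$ equals $\mathfrak e(g)$.

Take almost maximizers $f_j$ for $D(d_j)$, and let $f$ be a weak limit. By spectral convergence, $H_1f_j\to H_1f$ in $W^{1,2}$, and the Laplacians converge in $L^2$. So (F2) gives $\limsup D(d_j)\leq D(d_g)$.

On $(M,g)$, let $u=H_1f$ with $\|f\|_{L^2}\leq1$. The standard heat kernel and gradient estimates give $|\nabla u|+|\nabla\Delta u|\leq C$. Multiplying the Bochner formula by $\psi^2$ and integrating, we get
\[
\int\psi^2\big(|\nabla^2u|^2+h(\nabla u,\nabla u)\big)\leq\int\big(2\psi|\nabla\psi||\nabla u||\nabla^2u|+C\psi^2\big).
\]
Hence $\int\psi^2h(\nabla u,\nabla u)\leq C\|\psi\|^2_{W^{1,2}}$. Since $1\leq2\psi^2+2(1-\psi)^2$, it follows that
\[
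\mathcal R(u)=\int h(\nabla u,\nabla u)\leq C\,\mathfrak e(g,\psi).
\]
This proves the bound for $D$.

To estimate the capacity, let $t>0$. Using normal coordinates on small balls, choose finitely many smooth functions $\zeta_\alpha$ with $\sum\zeta_\alpha^2=1$ and smooth maps $u_\alpha:M\to\mathbb R^n$. We arrange that on the support of $\zeta_\alpha$ we have $|\nabla^2u_\alpha|\leq t$ and $|G_\alpha-I|\leq\frac14$, where $G_\alpha$ is the Gram matrix of the gradients of the components of $u_\alpha$.

We transfer these functions to $(M,d_j)$ as follows. For large $L$, the first $L$ functions of the limiting eigenbasis give a smooth embedding $\Phi:M\to\mathbb R^L$. Let $\Phi_j$ be the corresponding map on $(M,d_j)$, and let $\pi$ be the nearest point projection onto $\Phi(M)$. For smooth $f$ on $M$ and large $j$, put
\[
f^j=f\circ\Phi^{-1}\circ\pi\circ\Phi_j .
\]
This is a smooth function of finitely many eigenfunctions. By (F2) and the chain rule, these functions, their Laplacians and the inner products of their gradients are uniformly bounded and converge strongly.

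For smooth $\theta\geq0$ and $u$, the inequality in (F1) gives
\[
\int\theta^j|\nabla^2u^j|^2\leq\int\Big(\tfrac12\Delta\theta^j|\nabla u^j|^2+\theta^j(\Delta u^j)^2+\Delta u^j\langle\nabla\theta^j,\nabla u^j\rangle-\lambda\theta^j|\nabla u^j|^2\Big).
\]
The right hand side converges. Evaluating its limit with the Bochner formula on $(M,g)$, we obtain
\begin{equation}\label{eq-defect}
\limsup_{j\to\infty}\int\theta^j|\nabla^2u^j|^2\leq\int\theta\big(|\nabla^2u|^2+h(\nabla u,\nabla u)\big)\,dV_g .
\end{equation}

Let $G^j_\alpha$ be the Gram matrix of $u_\alpha^j$, and set
\[
\Theta^j_\alpha=\min\big\{1,(4|G^j_\alpha-I|-1)_+\big\},\qquad\Psi_j=\psi^j+(1-\psi^j)\sum_\alpha(\zeta^j_\alpha)^2\Theta_\alpha^j .
\]
Quasi-everywhere on $\cZ(d_j)$, every $G^j_\alpha$ is singular, so $\Psi_j=1$ there. Moreover, $\zeta_\alpha^j\Theta_\alpha^j\to0$ in $L^2$. The gradient of $\Theta^j_\alpha$ vanishes where $|G^j_\alpha-I|\geq\frac12$, so $|\nabla\Theta^j_\alpha|\leq C(n)|\nabla^2u^j_\alpha|$. Therefore
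\[
\Cp(\cZ(d_j))\leq\|\Psi_j\|^2_{W^{1,2}}\leq C\|\psi^j\|^2_{W^{1,2}}+C\sum_\alpha\int(1-\psi^j)^2(\zeta^j_\alpha)^2|\nabla^2u^j_\alpha|^2+o(1),
\]
with $C=C(n)$. We apply \eqref{eq-defect} with $\theta=(1-\psi)^2\zeta_\alpha^2$ and get
\[
\limsup_{j\to\infty}\Cp(\cZ(d_j))\leq C\big(\mathfrak e(g,\psi)+t^2\,\mathrm{Vol}(M,g)\big).
\]
Letting $t\to0$ and taking the infimum over $\psi$ proves the claim.
\end{proof}

Diameter and volume are continuous on $\cX_\lambda$, so the constant in the claim is locally bounded. By Theorem \ref{thm-conc}, every nonempty open subset of $\cX_\lambda$ contains metrics $d_g$ with $\mathfrak e(g)$ arbitrarily small. Hence, for every $i\in\mathbb N$, the set
\[
\{d:D(d)+\Cp(\cZ(d))<1/i\}
\]
has dense interior. The proposition follows from Baire's theorem.
\end{proof}

Suppose that $D(d)=0$. Then $\mathcal R$ vanishes on finite linear combinations of eigenfunctions, and by density on the domain of $\Delta$. So the measures \eqref{eq-bochner} vanish. By polarization,
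\begin{equation}\label{eq-identity}
\Delta G_{kl}=2\langle\nabla^2\varphi_k,\nabla^2\varphi_l\rangle+(2\lambda-\mu_k-\mu_l)G_{kl}.
\end{equation}
The tensor $\mathbf{Ric}$ is continuous and linear over test functions, and its total mass is the difference of the Hodge energy and the connection energy \cite[Section 3.6]{Gigli}. Hence
\begin{equation}\label{eq-weitz}
\mathbf{Ric}=\lambda\langle\cdot,\cdot\rangle\,m\qquad\text{and}\qquad\Delta\nabla\varphi_k=(\lambda-\mu_k)\nabla\varphi_k .
\end{equation}

\subsection{Parallel transport and the gradient estimate}

We start Brownian motion with the normalized measure $m$ and use the stochastic calculus of Dirichlet forms \cite[Chapters 4 and 5]{FOT}. Almost surely, the path avoids a given set of zero capacity, and a given quasi-continuous function is continuous along the path.

For progressively measurable $W_t\in T_{X_t}M$ that is locally square integrable in time, there is a continuous local martingale $\int\langle W,dX\rangle$. The covariation of two such martingales is $2\int\langle W,W'\rangle\,dt$. If $f\in W^{1,2}$ and $\Delta f\in L^1$, then
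\[
df(X_t)=\langle\nabla f,dX_t\rangle+\Delta f(X_t)\,dt .
\]

\begin{proposition}\label{prop-transport}
If $D(d)=0$ and $\Cp(\cZ(d))=0$, then $(M,d)$ has a unique stochastic parallel transport and is a weak solution of $\Ric=\lambda g$.
\end{proposition}

\begin{proof}
For $L\in\mathbb N$, let $G$ be the matrix $(G_{kl}(X_t))_{k,l\leq L}$. It is continuous in $t$, nonnegative, and of rank at most $n$. Let $\tau_L$ be the first time at which its $n$-th largest eigenvalue is at most $1/L$. This eigenvalue is nondecreasing in $L$, and the path avoids $\cZ(d)$. By compactness of bounded time intervals, $\tau_L\uparrow\infty$ almost surely.

Before time $\tau_L$, the Moore-Penrose inverse $G^+$ is bounded, and $\sum G^+_{kl}\nabla\varphi_k\otimes\nabla\varphi_l$ is the identity of $T_{X_t}M$. Define $L\times L$ matrices by
\[
dK_{kl}=\langle\nabla^2\varphi_l(\nabla\varphi_k),dX\rangle,\qquad d\Gamma=G^+dK,\qquad\Lambda=\mathrm{diag}(\lambda-\mu_k).
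\]
Then
\[
G\,d\Gamma=dK,\qquad(d\Gamma^TG\,d\Gamma)_{kl}=2\langle\nabla^2\varphi_k,\nabla^2\varphi_l\rangle\,dt .
\]
By (F1) and \eqref{eq-identity}, the process $Y=G$ therefore solves the linear equation
\begin{equation}\label{eq-Y}
dY=d\Gamma^TY+Y\,d\Gamma+d\Gamma^TY\,d\Gamma+(\Lambda Y+Y\Lambda)\,dt .
\end{equation}

Let $U=(U^1,\ldots,U^L)$, with columns in $T_{X_0}M$, be the unique solution up to time $\tau_L$ of
\begin{equation}\label{eq-U}
dU=U\,(d\Gamma+\Lambda\,dt),\qquad U_0^k=\nabla\varphi_k(X_0).
\end{equation}
By It\^o's formula, $U^TU$ also solves \eqref{eq-Y}, with the same initial value as $G$. Hence $U^TU=G$. So for $t<\tau_L$ there is a unique isometry $P_t$ with $P_t\nabla\varphi_k(X_t)=U^k_t$ for all $k\leq L$.

For any family of isometries $P_t$, and $U^k=P_t\nabla\varphi_k(X_t)$, the $k$-th column of $U\,d\Gamma$ equals $P_t\nabla^2\varphi_k(dX_t)$. In view of \eqref{eq-weitz}, equation \eqref{eq-U} is thus equivalent to \eqref{eq-ito} for $\varphi_1,\ldots,\varphi_L$. By uniqueness for \eqref{eq-U}, the isometries obtained for different $L$ agree. They define the unique stochastic parallel transport for all times.

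The local martingales $e^{(\mu_k-\lambda)t}P_t\nabla\varphi_k(X_t)$ are bounded on bounded time intervals, so they are martingales. By linearity and density, for all $f\in W^{1,2}$ and $s\leq t$ we get
\begin{equation}\label{eq-commute}
\mathbb E\big[e^{-\lambda t}P_t\nabla f(X_t)\,\big|\,\mathcal F_s\big]=e^{-\lambda s}P_s\nabla H_{t-s}f(X_s).
\end{equation}

Now let $F=f_1(X_{t_1})\cdots f_k(X_{t_k})$ with $0\leq t_1<\dots<t_k$. Put $u_k=f_k$ and $u_i=f_i\,H_{t_{i+1}-t_i}u_{i+1}$, so that $\mathbb E_x[F]=H_{t_1}u_1(x)$. By \eqref{eq-commute} with $s=0$,
\[
\nabla_x\mathbb E_x[F]=\mathbb E_x\big[e^{-\lambda t_1}P_{t_1}\nabla u_1(X_{t_1})\big].
\]
Expand $\nabla u_1$ by the product rule. Apply the Markov property to the term containing $\nabla f_1$, and \eqref{eq-commute} to the other term. By induction we obtain
\begin{equation}\label{eq-formula}
\nabla_x\mathbb E_x[F]=\mathbb E_x\Big[\sum_{i=1}^ke^{-\lambda t_i}P_{t_i}\nabla^{(i)}f(X_{t_1},\ldots,X_{t_k})\Big]
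\end{equation}
for almost every $x$. By linearity this holds for all test functions, and \eqref{eq-weak} follows. Since $\mathbb E_x[F]$ is Lipschitz in $x$, the left hand side of \eqref{eq-weak} agrees almost everywhere with its local Lipschitz slope \cite{Cheeger}.
\end{proof}

\subsection{Tangent cones and failure of regularity}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Properties (i) and (ii) hold on a dense $G_\delta$ set, by Proposition \ref{prop-generic}, Proposition \ref{prop-transport} and \eqref{eq-weitz}.

Let $\vartheta_d(x,s)$ be $m(B(x,s))$ divided by the volume of an $s$-ball in the simply connected space form with $\Ric=\lambda g$. For fixed $s$, this is continuous in $(d,x)$ by volume convergence. Since $M$ is compact, the sets
\[
\mathcal U_i=\Big\{d:\text{ for some }s<\tfrac1i\text{ we have }1-\tfrac1i<\vartheta_d(x,s)<1-s^3\text{ for all }x\Big\}
\]
are open. For a smooth metric we have the uniform expansion
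\begin{equation}\label{eq-volume}
\vartheta_{d_g}(x,s)=1-\frac{\tr h(g)(x)}{6(n+2)}\,s^2+O(s^4).
\end{equation}
So $\mathcal U_i$ contains $d_g$ for every $g\in\cS_\lambda$, and is therefore dense.

Let $d$ lie in the $G_\delta$ set above and in all $\mathcal U_i$. By the Bishop-Gromov inequality, the volume density equals one at every point. By volume rigidity \cite{CC,DG}, this gives (iii).

Suppose that some open set is locally isometric to a smooth Riemannian manifold. The eigenfunctions are smooth there, and their gradients span the tangent space almost everywhere. Comparing \eqref{eq-identity} with the classical Bochner formula shows that $\Ric=\lambda g$ on this set. Then \eqref{eq-volume} gives $\vartheta_d(x,s)=1+O(s^4)$ at its points. This contradicts $d\in\mathcal U_i$ for large $i$, and proves (iv).
\end{proof}

\section{Applications}\label{sec-app}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
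For any metric $g$, the tensor $h(g)/|\lambda|$ converges uniformly to $g$ as $\lambda\to-\infty$. Since $I\in\cC$, we have $g\in\cS_\lambda$ for all sufficiently negative $\lambda$. For a given $\lambda<0$, the same argument shows that $s^2g\in\cS_\lambda$ for large $s$. Both assertions now follow from Theorem \ref{thm-main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flat}]
For an orthonormal basis $e_1,\ldots,e_n$ we have
\[
\tfrac12R-\Ric(e_1,e_1)=\sum_{2\leq i<j}\sec(e_i,e_j).
\]
So positive sectional curvature implies $g\in\cS_0$. If $g$ is Einstein with positive constant, then $g\in\cS_0$ because $I\in\cC$. In both cases Theorem \ref{thm-main} applies.
\end{proof}

Finally, we compare Definition \ref{def-weak} with Naber's two-sided Ricci bound. For $s\geq0$, write $\nabla_s^\parallel F=\sum_{t_i\geq s}P_{t_i}\nabla^{(i)}f$. Then
\[
\sum_ie^{-\lambda t_i}P_{t_i}\nabla^{(i)}f=\nabla_0^\parallel F-\lambda\int_0^\infty e^{-\lambda s}\,\nabla^\parallel_sF\,ds .
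\]
Hence every weak solution satisfies
\[
|\nabla_x\mathbb E_x[F]|\leq\mathbb E_x\Big[|\nabla_0^\parallel F|+|\lambda|\int_0^\infty e^{|\lambda|s}|\nabla_s^\parallel F|\,ds\Big].
\]
This is the estimate $\mathrm{BR}(|\lambda|,\infty)$ of \cite{Naber,CH}, written for the generator $\Delta$ in place of $\frac12\Delta$. So this estimate does not imply any partial regularity either.

\end{document}
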